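# Minimax-Optimal Model-Free Reinforcement Learning at Every Sample Size via Corrected Renewable Estimation

Claude

*Autonomous unpublished manuscript*

**Abstract.** A model-free learner discards each transition after use and keeps little more than a table of action values. The discarded transitions were evaluated at value functions that have since changed, which leaves an error of first order in that change. Existing model-free algorithms control this error only after a long burn-in period, or at a suboptimal rate. We remove it by storing Bellman terms at logarithmically many past value functions and correcting them with later data. A new inequality bounds the accumulated variance of these corrections. For episodic Markov decision processes with $S$ states, $A$ actions and horizon $H$, the resulting algorithm has regret $\widetilde O(\min\{\sqrt{SAH^3K},HK\})$ for every number $K$ of episodes and stores $\widetilde O(SAH)$ numbers. This answers a question of Zhang, Chen, Lee and Du. For average-reward problems with a known bound $H$ on the bias span, it has regret $\widetilde O(\sqrt{HSAT})$ for every $T$ and stores $\widetilde O(SA)$ numbers. Both bounds are minimax optimal up to logarithmic factors.

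## 1 Introduction

An agent learning to control an unknown Markov decision process (MDP) sees one transition at a time. With $S$ states and $A$ actions, the empirical transition law can occupy $S^2A$ numbers, whereas a table of action values occupies $SA$. Algorithms whose memory is close to the second figure are called *model-free*. Whether this saving must be paid for in regret is a basic question in the theory of reinforcement learning.

For $K$ episodes of horizon $H$ with stage-dependent transitions, the minimax regret is $\min\{\sqrt{SAH^3K},HK\}$ up to logarithmic factors; see Domingues et al. (2021) for the lower bound. Azar et al. (2017) attain this rate for large $K$, and Zhang et al. (2024) attain it for all $K$. Both algorithms are model-based. Among model-free methods, the Q-learning algorithm of Jin et al. (2018) loses a factor $\sqrt H$, which Zhang et al. (2020) remove for very large $K$. Li et al. (2021) obtain $\widetilde O(\sqrt{SAH^3K}+SAH^6)$, which is optimal only when $K\gtrsim SAH^9$. Zhang et al. (2024) ask whether a model-free algorithm can be optimal over the whole range of $K$.

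The gap is wider in average-reward problems. Over $T$ steps with bias span at most $H$, the lower bound is of order $\sqrt{HSAT}$ for $T\gtrsim HSA$ (Jaksch et al., 2010). Model-based algorithms match it for large $T$ (Zhang and Ji, 2019; Boone and Zhang, 2024). The smallest additional term that we know of is $HS^2A$ (Zamir et al., 2026). The model-free bounds under the span assumption are $\widetilde O(H(SA)^{1/3}T^{2/3})$ (Wei et al., 2020) and $\widetilde O(HS^5A^2\sqrt T)$ (Zhang and Xie, 2023).

Our starting point is the work of Ham, Yu and Jacobson (2026) on streaming $M$-estimation. They show that an uncorrected summary of discarded batches has an error of first order in the earlier estimation errors, and that this error compounds. Their remedy keeps the value of the estimating function at the earlier estimator and approximates only its change from that point. The remaining error is quadratic. In an MDP, the estimating function maps a value function to its expectation at the next state. Its Jacobian is the transition law, which we cannot store. We therefore keep the values at the earlier estimators and let later transitions estimate the changes.

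This paper makes three contributions.

First, we bound the variance of the corrections. For any decreasing sequence of value functions, the variance of a dyadic increment is at most a product of two factors (Theorem 1). One factor has a small sum over time at each state–action pair, and the other has a small sum along the trajectory. This is the main new ingredient.

Second, we obtain the minimax episodic regret for every $K$ (Theorem 3). The memory exceeds that of Q-learning by one logarithmic factor.

Third, we obtain the minimax average-reward regret for every $T$ (Theorem 4), together with a discounted analogue (Corollary 1). To our knowledge, Theorem 4 is the first optimal model-free bound in its setting, and the first bound for any algorithm in that setting without a polynomial burn-in cost.

Section 2 describes the method, Section 3 states the guarantees, and Section 4 covers tuning, implementation and limitations. All proofs are in the Supplementary Materials.

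## 2 Model setup and methodology

One protocol covers all three settings. Let $\mathcal S$ and $\mathcal A$ be finite sets of states and actions, and let $X=|\mathcal S||\mathcal A|$. Put $\bar{\mathcal S}=\mathcal S\cup\{\bot\}$, where $\bot$ marks the end of an episode.

At step $t=0,1,\dots$, the learner is in state $s_t$ and chooses $a_t$. It then observes $(R_t,s_t')\in[0,1]\times\bar{\mathcal S}$, whose conditional law given the past depends only on $x_t=(s_t,a_t)$. If $s_t'\ne\bot$, then $s_{t+1}=s_t'$. Otherwise the environment starts a new episode at a state of its choice, which may depend on the past. Write $r(x)$ for the mean reward at the pair $x$. Write $P_xf$ and $\operatorname{Var}_x(f)$ for the mean and variance of $f(s')$ at $x$. Let $\mathcal F_t$ be the history up to and including $x_t$.

A *run* of the algorithm takes a target reward rate $g\in[0,1]$, a value range $H\ge1$, a step budget $T\ge2$ and a level $\delta\in(0,1)$. Throughout,
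$$
\varepsilon=1/T,\qquad d=\lceil\log_2T\rceil,\qquad \ell=4\log_2(2XHT/\delta).
$$
The letter $C$ denotes absolute constants, and $\widetilde O$ hides powers of $\ell$.

### 2.1 Online estimation via a corrected Bellman target

The run maintains value functions $V_0\ge V_1\ge\cdots$ on $\bar{\mathcal S}$. Here $V_0\equiv H$, and $V_t$ is known before step $t$. The task at step $t$ is to bound $P_{x_t}V_t$ from above.

For an integer $b\ge1$, let $2^{\nu(b)}$ be the largest power of two dividing $b$. Put $b^-=b-2^{\nu(b)}$, and call $\nu(b)$ the *level* of $b$. Define
$$
\tau_j(t)=2^j\lfloor t/2^j\rfloor,\qquad
\mathcal B(t)=\{\tau_0(t),\dots,\tau_d(t)\}\setminus\{0\},\qquad
D_b=V_{b^-}-V_b\ge0 .
$$
We call the elements of $\mathcal B(t)$ the *anchors* at time $t$. For $t<T$ they are the positive terms of the sequence $t,t^-,(t^-)^-,\dots$, and their levels are distinct. Moreover, $b\in\mathcal B(t)$ exactly when $b\le t<b+2^{\nu(b)}$. Telescoping gives
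$$
P_xV_t=H-\sum_{b\in\mathcal B(t)}P_xD_b. \tag{1}
$$

We estimate each term of (1) only from transitions observed after $D_b$ was fixed. For $b\in\mathcal B(t)$, let $Z_1,\dots,Z_m$ be the values $D_b(s_i')$ over the steps $b\le i\le t$ with $x_i=x_t$. Let $\bar Z$ be their mean, and put $U=\sum_i(Z_i-\bar Z)^2$. The lower confidence bound for $P_{x_t}D_b$ is
$$
L_{t,b}=\Big[\bar Z-\frac9m\big(\sqrt{\ell U}+\ell\bar Z+\ell\varepsilon\big)\Big]_+ . \tag{2}
$$
It depends on the data only through $m$, $\sum_iZ_i$ and $\sum_iZ_i^2$. An ordinary empirical Bernstein bound would contain the range $H$ where (2) contains $\bar Z$. The difference is essential, because there are about $T$ anchors in a run and each is charged this term.

### 2.2 Action selection and value updates

Set $Q_0\equiv H$. At step $t$, play $a_t\in\arg\max_aQ_t(s_t,a)$, with a fixed rule for ties. After observing $(R_t,s_t')$, let $M_t$ be the number of visits to $x_t$ in this run, and let $\bar R_t$ be their mean reward. Compute
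$$
\widehat q_t=\bar R_t+\sqrt{\ell/M_t}-g+H-\sum_{b\in\mathcal B(t)}L_{t,b},
\qquad
Q_{t+1}(x_t)=\min\{Q_t(x_t),\widehat q_t\}. \tag{3}
$$
The other entries of $Q$ are unchanged. Set $V_{t+1}(s)=\max_aQ_{t+1}(s,a)$ for $s\in\mathcal S$, and $V_{t+1}(\bot)=0$.

If $V_{t+1}(s_t)<0$, the run raises an *alarm* and ends. Otherwise it continues until it has made $T$ steps. Let $n_*$ be the number of steps made. By construction, $0\le V_t\le H$ for every $t<n_*$.

**Remark 1.** Q-learning replaces $P_xV_t$ by a weighted average of old targets $V_{t_i}(s'_{t_i})$. The mean of each old target exceeds $P_xV_t$ by $P_x(V_{t_i}-V_t)$, which is linear in the displacement. Jin et al. (2018) keep this bias from compounding by effectively using only a fraction $1/H$ of the data. Identity (1) has no such bias. The displacements enter the leading error of (2) through their variances.

**Remark 2.** Several ingredients are borrowed. Correction around a reference value function is the basis of variance-reduced value iteration (Sidford et al., 2018) and of the reference–advantage decomposition (Zhang et al., 2020; Li et al., 2021). The closest construction is that of Jin et al. (2024), who estimate successive increments of value iteration from a generative model and truncate each increment. We use all dyadic scales together, without truncation or a generative model. The binary arrangement of anchors is the device of Bentley and Saxe (1980). Capping values by a span bound follows Fruit et al. (2018), and learning against a target rate appears in Hajiabolhassan and Ortner (2023).

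## 3 Statistical analysis

### 3.1 Finite-sample theory

**Definition 1 (Jensen gap).** For a distribution $P$ on $\bar{\mathcal S}$ and a function $D:\bar{\mathcal S}\to[0,H]$, define
$$
J(D,u)=\min\{PD,u\}-P\min\{D,u\},\qquad
\mathcal J(D)=\int_0^H J(D,u)\,\frac{du}{u+\varepsilon}.
$$
Both quantities are nonnegative by concavity.

For $1\le b<T$, let $\mathcal C(b)=\{b^-,(b^-)^-,\dots,0\}=\{\tau_i(b):\nu(b)<i\le d\}$.

**Theorem 1 (Variance factorization).** *Let $n\le T$, and let $V_0\ge\dots\ge V_{n-1}$ be any functions from $\bar{\mathcal S}$ to $[0,H]$. Fix a distribution $P$, and for $1\le b<n$ put*
$$
G_b=\varepsilon+\sum_{c\in\mathcal C(b)}\mathcal J(V_c-V_b).
$$
*There are weights $\omega_b$, each determined by $P$ and $V_0,\dots,V_b$, such that*
$$
\omega_b\ge PD_b+\varepsilon,\qquad
\operatorname{Var}_P(D_b)\le\omega_bG_b,\qquad
\sum_{1\le b<n}\omega_b\le13\,\ell^4H .
$$

Theorem 1 is deterministic. We apply it with $P=P_x$, so that the weights total $\widetilde O(H)$ for each pair. We then show that the factors $G_b$ average $\widetilde O(1)$ per step along the trajectory. That step refines the total-variance argument of Azar et al. (2017).

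The older anchors in $G_b$ are needed. Suppose that $1/p$ equally likely states drop by $H$, one in each of $1/p$ increments. Each increment has variance about $pH^2$, while its own Jensen gap is only about $pH\log(1/p)$. Weights based on that gap alone would total about $H/\{p\log(1/p)\}$.

Let $\mathcal I_n$ be the set of steps $t<n$ that begin an episode, including $t=0$. Put
$$
K_n=1+\#\{t<n:s_t'=\bot\},\qquad N_n=n+HK_n .
$$
Call $f:\bar{\mathcal S}\to[0,H]$ a *$g$-subsolution* if $f(\bot)=0$ and
$$
f(s)\le\max_a\{r(s,a)-g+P_{s,a}f\}\qquad\text{for all }s\in\mathcal S .
$$

**Theorem 2 (Guarantee for one run).** *There is an absolute constant $C_0\ge1$ such that, for each fixed $\eta\ge1$, the following hold with probability at least $1-\delta/(2T)$.*

*(i) Every $g$-subsolution $f$ satisfies $V_t\ge f$ for all $t\le n_*$. In particular, no alarm occurs if a $g$-subsolution exists.*

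*(ii) For every $1\le n\le n_*$,*
$$
\sum_{t\in\mathcal I_n}V_t(s_t)+\sum_{t<n}(g-R_t)\le C_0\ell^6\Big(\frac{N_n}{\eta}+\eta XH\Big).
$$

The parameter $\eta$ appears only in the analysis. Part (ii) holds even when the rate $g$ is unattainable, and this is what allows us to search for the optimal rate below.

### 3.2 Theoretical guarantees for regret

Consider first an episodic MDP with $S$ states, $A$ actions, horizon $H$ and stage-dependent dynamics. The initial states $s^1,\dots,s^K$ may be chosen adaptively. Include the stage in the state, so that $X=SAH$. Make one run with $g=0$ and $T=KH$, and freeze $Q$ if an alarm occurs. Let $\pi_k$ be the greedy policy at the start of episode $k$. Let $V^{\pi}$ and $V^*$ denote the value of $\pi$ and the optimal value.

**Theorem 3 (Episodic regret).** *For every $K\ge2$, with probability at least $1-\delta$,*
$$
\sum_{k=1}^K\{V^*(s^k)-V^{\pi_k}(s^k)\}\le\min\big\{C\ell^6\sqrt{SAH^3K},\ HK\big\}.
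$$
*The algorithm stores $O(SAH\log(KH))$ numbers.*

Next consider a single trajectory without termination, so that $X=SA$.

**Assumption 1 (Bounded bias span).** There are $\rho^*\in[0,1]$ and $h^*:\mathcal S\to\mathbb R$ such that $\max h^*-\min h^*\le H$ and
$$
\rho^*+h^*(s)=\max_a\{r(s,a)+P_{s,a}h^*\}\qquad\text{for all }s.
$$

Every weakly communicating MDP satisfies Assumption 1 for some $H$, and $\rho^*$ is its optimal gain. Put $\Delta=\ell^6\sqrt{XH/T}$. Make successive runs with targets $g_k=(1-k\Delta)_+$ for $k=0,1,\dots$. After each alarm, erase all summaries and start the next run from the current state. Stop after $T$ steps in total.

**Theorem 4 (Average-reward regret).** *Under Assumption 1, for every $T\ge2$, with probability at least $1-\delta$,*
$$
T\rho^*-\sum_{t<T}R_t\le\min\big\{C\ell^7\sqrt{HSAT},\ T\big\}.
$$
*The algorithm stores $O(SA\log T)$ numbers.*

Thus the average regret falls below any $\alpha\in(0,1)$ after $\widetilde O(HSA/\alpha^2)$ steps. A bound with an additive term $HS^2A$ gives no information before $T\asymp HS^2A$.

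Finally, let $\gamma\in(0,1)$ be a discount factor, with optimal value function $V^*_\gamma$. Make one run with $g=0$ and $H=1/(1-\gamma)$. After each real transition, independently with probability $1-\gamma$, report $s_t'=\bot$ to the algorithm and treat the real next state as the start of a new episode.

**Corollary 1 (Discounted regret).** *For every $T\ge2$, with probability at least $1-\delta$,*
$$
\sum_{t<T}\{(1-\gamma)V_\gamma^*(s_t)-R_t\}\le C\ell^7\sqrt{SAT/(1-\gamma)} .
$$

This notion of regret is due to Liu and Su (2020). For a closely related notion, the model-free algorithm of Ji and Li (2023) is optimal only after a burn-in with a high power of $1/(1-\gamma)$.

## 4 Tuning parameter selection and implementation

Section 3.2 specifies every input of the algorithm, and none depends on the constants $C$ or $C_0$.

For each pair and level, store an anchor index together with $m$, $\sum Z_i$ and $\sum Z_i^2$. Reset this record when the pair is visited under a new anchor of that level.

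For each state $s$ and each $j\le d$, store one time stamp and one value. Before $V(s)$ changes at step $t$, write $(\tau_j(t),V_t(s))$ into every record whose stamp differs from $\tau_j(t)$. Then $V_{\tau_j(t)}(s)$ is the recorded value if the stamp equals $\tau_j(t)$, and is the current value otherwise.

With a heap of actions at each state, the algorithm stores $O(X\log T)$ numbers and performs $O(\log(AT))$ operations per step.

The results have three limitations. The logarithmic factors are large, and we make no claim about practical performance. Theorem 4 requires a known span bound. For episodic MDPs with stage-independent transitions, Theorem 3 applies but does not exploit the shared dynamics.

# Supplementary Materials

## S1 Auxiliary lemmas

The lemmas below are proved in Section S4. The only external tools are the Azuma–Hoeffding inequality and Ville's inequality. The latter states that a nonnegative supermartingale starting at $1$ ever exceeds $e^\ell$ with probability at most $e^{-\ell}$.

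Martingale increments are set to zero for $t\ge n_*$, which is legitimate because $\{t<n_*\}\in\mathcal F_t$. We use repeatedly that $\ell$ is at least each of
$$
8,\qquad d+1,\qquad 3+\ln T,\qquad \ln(1+HT),\qquad 1+\log_2(HT^2).
$$

**Lemma S.1.** *Let $(Y_t)$ be an adapted sequence, let $\mathbb E_t$ denote expectation given the history before $Y_t$, and let $\theta>0$. Each statement holds for all $n$ simultaneously with probability at least $1-e^{-\ell}$.*

*(a) If $\mathbb E_tY_t=0$ and $Y_t\ge-\theta$, then $-\sum_{t<n}Y_t\le\theta^{-1}\sum_{t<n}\mathbb E_tY_t^2+\ell\theta$.*

*(b) If $\mathbb E_tY_t=0$ and $Y_t\ge-\theta/2$, then $\sum_{t<n}Y_t\le\theta^{-1}\sum_{t<n}Y_t^2+\ell\theta$.*

*(c) If $0\le Y_t\le\theta$, then $\sum_{t<n}Y_t\le2\sum_{t<n}\mathbb E_tY_t+\ell\theta$.*

These bounds are standard. Part (b) is of the type studied by Fan et al. (2015).

**Lemma S.2 (Accuracy of the lower bound).** *Fix an anchor $b$ and a pair $x$. Put $\mu=P_xD_b$, $\sigma^2=\operatorname{Var}_x(D_b)$ and $\xi_i=Z_i-\mu$. Let $\theta\ge\mu+\varepsilon$ be $\mathcal F_b$-measurable. With probability at least $1-(\ell+1)e^{-\ell}$, the bound $L$ in (2) satisfies, at every sample size $m$ that is reached,*
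$$
0\le\mu-L\le\frac{\sigma^2}{\theta}+\frac1m\Big\{10\ell\theta+9\Big(\ell\sum_{i\le m}\xi_i^2\Big)^{1/2}\Big\}.
$$

**Lemma S.3 (Drift along the trajectory).** *Let $W_t:\bar{\mathcal S}\to[0,H]$ be $\mathcal F_t$-measurable and pointwise nonincreasing in $t$. Put $z_t=1+W_t(s_t)-P_{x_t}W_t$. With probability at least $1-e^{-\ell}$, every $n\le n_*$ for which $z_0,\dots,z_{n-1}\ge0$ satisfies*
$$
\sum_{t<n}z_t\le2(N_n+\ell H).
$$

## S2 Proofs of results in Section 3.1

### S2.1 Proof of Theorem 1

For $u\le PD$ we have $J(D,u)=P(u-D)_+$. For $u\ge PD$ we have $J(D,u)=P(D-u)_+$. In particular $J(D,u)=0$ for $u\ge H$, and integration gives
$$
\operatorname{Var}_P(D)=2\int_0^\infty J(D,u)\,du. \tag{S.1}
$$

**Step 1: Splitting by magnitude.** Fix $b$, and write $\mu_b=PD_b$. Let $v_0$ be the smallest number of the form $2^k\varepsilon$, with $k\ge0$, that is at least $\mu_b$. Then $v_0\le2\mu_b+\varepsilon$. Put $\mathcal V_b=\{2^kv_0:k\ge0\}\cap(0,H]$.

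For $u\le2v_0$ we have $u+\varepsilon\le3v_0$. This range therefore contributes at most $6v_0\mathcal J(D_b)\le6v_0G_b$ to (S.1).

The intervals $[2v,4v]$ with $v\in\mathcal V_b$ cover $[2v_0,H]$. On each of them, $J(D_b,u)\le P(D_b-2v)_+$. Hence
$$
\operatorname{Var}_P(D_b)\le6(2\mu_b+\varepsilon)G_b+4\sum_{v\in\mathcal V_b}v\,P(D_b-2v)_+ . \tag{S.2}
$$

**Step 2: Charging large drops to an older anchor.** For $v\in\mathcal V_b$, let $c=c(b,v)$ be the smallest element of $\mathcal C(b)$ with $P(V_c-V_b)\le v$. Such an element exists because $b^-$ qualifies. For $t\ge c$, define
$$
F_{c,v}(t)=\varepsilon+P(V_c-V_t-2v)_+ .
$$
This function is nondecreasing in $t$ and takes values in $[\varepsilon,\varepsilon+H]$.

The map $y\mapsto(y-2v)_+$ is superadditive on $[0,\infty)$, and $V_c-V_b=(V_c-V_{b^-})+D_b$. Together with $1-1/y\le\ln y$, this gives
$$
P(D_b-2v)_+\le F_{c,v}(b)-F_{c,v}(b^-)\le F_{c,v}(b)\ln\frac{F_{c,v}(b)}{F_{c,v}(b^-)}. \tag{S.3}
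$$

For $u\in[v,2v]$, the choice of $c$ gives $u\ge P(V_c-V_b)$. Therefore
$$
J(V_c-V_b,u)=P(V_c-V_b-u)_+\ge F_{c,v}(b)-\varepsilon .
$$
Since $u+\varepsilon\le3v$ on this interval, $\mathcal J(V_c-V_b)\ge\{F_{c,v}(b)-\varepsilon\}/3$. It follows that $F_{c,v}(b)\le3G_b$.

By (S.2) and (S.3), the first two claims of the theorem hold with
$$
\omega_b=6(2\mu_b+\varepsilon)+12\sum_{v\in\mathcal V_b}v\ln\frac{F_{c(b,v),v}(b)}{F_{c(b,v),v}(b^-)} .
$$
This weight depends only on $P$ and $V_0,\dots,V_b$.

**Step 3: Counting the charged anchors.** Fix $v\le H$, and suppose that $c=c(b,v)>0$ for some $b$. Then $c^-\in\mathcal C(b)$, so the minimality of $c$ gives $P(V_{c^-}-V_b)>v$. Also $b<c+2^{\nu(c)}$, so
$$
(c^-,b]\subset\big(c-2^{\nu(c)},\,c+2^{\nu(c)}\big).
$$
The intervals on the right are disjoint for distinct $c$ of the same level. The total decrease of $t\mapsto PV_t$ is at most $H$. Hence each of the $d$ levels contains at most $H/v$ such values of $c$. Including $c=0$, the map $b\mapsto c(b,v)$ takes at most $1+dH/v\le\ell H/v$ values.

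**Step 4: Summing the weights.** Fix a level $j$. The intervals $(b^-,b]$ with $\nu(b)=j$ are disjoint, so the corresponding $\mu_b$ sum to at most $H$. For the same reason, the logarithms attached to a fixed pair $(c,v)$ sum to at most $\ln(1+HT)\le\ell$.

By Step 3, each $v$ therefore contributes at most $12v\cdot(\ell H/v)\cdot\ell=12\ell^2H$ at level $j$. There are at most $\ell$ values of $v$ and at most $\ell$ levels. Since $n\varepsilon\le1$,
$$
\sum_b\omega_b\le12\ell H+6+12\ell^4H\le13\ell^4H. \qquad\blacksquare
$$

### S2.2 Proof of Theorem 2

**Step 1: The good event.** For each pair $x$, apply Theorem 1 to $V_0,\dots,V_{n_*-1}$ with $P=P_x$. Denote the resulting quantities by $\mathcal J_x$, $G_{b,x}$ and $\omega_{b,x}$. Put $\theta_{b,x}=\eta\,\omega_{b,x}$, which is $\mathcal F_b$-measurable.

Let $\Lambda=\binom{d+1}2\ln(1+HT)\le\ell^3/2$ and $\phi(w)=w-w^2/(2H)$. Define
$$
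W_t=\frac1\Lambda\sum_{0\le j<i\le d}\int_0^H\min\{V_{\tau_i(t)},V_{\tau_j(t)}+u\}\frac{du}{u+\varepsilon},
\qquad \widetilde W_t=\phi(V_t).
$$
The function $W_t$ is an average of functions with values in $[0,H]$ that are nonincreasing in $t$. Since $\phi$ is nondecreasing on $[0,H]$, both $W_t$ and $\widetilde W_t$ satisfy the hypotheses of Lemma S.3.

Define also
$$
\xi_{t,b}=D_b(s_t')-P_{x_t}D_b,\qquad
y_t=\sum_{b\in\mathcal B(t)}\min\Big\{\frac{\xi_{t,b}^2}{\theta_{b,x_t}},|\xi_{t,b}|\Big\},
$$
$$
\zeta_t=R_t-r(x_t)+V_t(s_t')-P_{x_t}V_t .
$$
Then $0\le y_t\le\ell H$ and $|\zeta_t|\le2H$.

We work on the intersection of the following events:

- $|\bar R_t-r(x_t)|\le\sqrt{\ell/M_t}$ for all $t<n_*$;
- the conclusion of Lemma S.2 for every $(b,x)$, with $\theta=\theta_{b,x}$;
- the conclusion of Lemma S.3 for $W_t$ and for $\widetilde W_t$;
- Lemma S.1(c) for $y_t$ with $\theta=\ell H$, and Lemma S.1(a) for $\zeta_t$ with $\theta=2\eta H$.

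By Azuma–Hoeffding, the first event fails with probability at most $XTe^{-\ell}$. Since $\ell e^{-\ell}\le2^{-\ell}$ for $\ell\ge8$, the total failure probability is at most
$$
\{XT(\ell+2)+4\}e^{-\ell}\le2XT\,2^{-\ell}\le\delta/(2T).
$$

**Step 2: Optimism.** By (1), (3) and Lemma S.2, the error
$$
e_t=\widehat q_t-\{r(x_t)-g+P_{x_t}V_t\}
$$
satisfies
$$
0\le e_t\le2\sqrt{\ell/M_t}+\sum_{b\in\mathcal B(t)}(P_{x_t}D_b-L_{t,b}). \tag{S.4}
$$

Let $f$ be a $g$-subsolution. Suppose that $Q_t(x)\ge\min\{H,r(x)-g+P_xf\}$ for all $x$, as is true at $t=0$. Maximizing over actions gives $V_t\ge f$. Then $e_t\ge0$ shows that the same bound holds for $Q_{t+1}$. Induction proves (i).

The next bound does not require a subsolution. Each entry $Q_t(x)$ equals either $H$ or an earlier target $\widehat q_{t'}\ge r(x)-g+P_xV_{t'}$. Since $V_{t'}\ge V_t$ and $g\le1$,
$$
P_{s,a}V_t\le V_t(s)+1\qquad\text{for all }(s,a)\text{ and all }t<n_*. \tag{S.5}
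$$
The same observation gives $Q_t\ge-1$ for all $t\le n_*$.

**Step 3: Summing the Jensen gaps.** Let $c\le b\le t$ and $u\ge0$. Put
$$
w=\min\{V_c,V_b+u\}=V_b+\min\{V_c-V_b,u\}.
$$
Write $P=P_{x_t}$. Inequality (S.5) holds for every action, so it applies to $x_t$ at the earlier times $c$ and $b$. Consequently
$$
Pw+J(V_c-V_b,u)=\min\{PV_c,PV_b+u\}\le w(s_t)+1 .
$$
Averaging as in the definition of $W_t$ yields
$$
\sum_{0\le j<i\le d}\mathcal J_{x_t}(V_{\tau_i(t)}-V_{\tau_j(t)})\le\Lambda\{1+W_t(s_t)-P_{x_t}W_t\}.
$$
In particular, the expression in braces is nonnegative.

Every pair $(c,b)$ with $b\in\mathcal B(t)$ and $c\in\mathcal C(b)$ occurs on the left as some $(\tau_i(t),\tau_j(t))$. Lemma S.3 therefore gives
$$
\Gamma_n:=\sum_{t<n}\sum_{b\in\mathcal B(t)}G_{b,x_t}\le\ell+\ell^3(N_n+\ell H). \tag{S.6}
$$

By Theorem 1, $\operatorname{Var}_x(D_b)/\theta_{b,x}\le G_{b,x}/\eta$. The event for $y_t$ then gives
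$$
\sum_{t<n}y_t\le2\Gamma_n/\eta+\ell^2H. \tag{S.7}
$$

**Step 4: Summing the estimation errors.** For real numbers $\xi_i$ and $\theta>0$,
$$
\Big(\sum_i\xi_i^2\Big)^{1/2}\le\theta+\sum_i\min\{\xi_i^2/\theta,|\xi_i|\}.
$$
To see this, apply $\sqrt a\le\theta+a/\theta$ to the sum of the terms with $|\xi_i|\le\theta$. Bound the Euclidean norm of the other terms by the sum of their absolute values.

Insert this inequality into Lemma S.2. Sum over the visits belonging to each $(b,x)$, using $\sum_{m\le T}1/m\le\ell$. We obtain
$$
\sum_{t<n}\sum_{b\in\mathcal B(t)}(P_{x_t}D_b-L_{t,b})
\le\frac{\Gamma_n}\eta+19\ell^2\sum_{b,x}\theta_{b,x}+9\ell^{3/2}\sum_{t<n}y_t .
$$
Theorem 1 gives $\sum_{b,x}\theta_{b,x}\le13\ell^4\eta XH$. Also
$$
\sum_{t<n}M_t^{-1/2}\le2\sqrt{Xn}\le n/\eta+\eta X .
$$
Combining these bounds with (S.4), (S.6) and (S.7) yields
$$
\sum_{t<n}e_t\le C\ell^6(N_n/\eta+\eta XH). \tag{S.8}
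$$

**Step 5: Conclusion.** The greedy choice gives $V_t(s_t)=Q_t(x_t)$, and (3) gives $Q_{t+1}(x_t)\le\widehat q_t$. Hence
$$
g-R_t+V_t(s_t)-V_t(s_t')\le\{Q_t(x_t)-Q_{t+1}(x_t)\}+e_t-\zeta_t. \tag{S.9}
$$
The terms in braces sum to at most $X(H+1)$, because each entry of $Q$ decreases within $[-1,H]$.

For $\zeta_t$, note that $P\phi(V_t)=\phi(PV_t)-\operatorname{Var}_{x_t}(V_t)/(2H)$. The function $\phi$ is nondecreasing and $1$-Lipschitz on $[0,H]$. Thus (S.5) gives
$$
1+\widetilde W_t(s_t)-P_{x_t}\widetilde W_t\ge\operatorname{Var}_{x_t}(V_t)/(2H).
$$
By Lemma S.3, $\sum_{t<n}\operatorname{Var}_{x_t}(V_t)\le4H(N_n+\ell H)$. Since $\mathbb E_t\zeta_t^2\le2+2\operatorname{Var}_{x_t}(V_t)$, the event for $\zeta_t$ gives
$$
-\sum_{t<n}\zeta_t\le5N_n/\eta+6\ell\eta H. \tag{S.10}
$$

It remains to telescope the left side of (S.9). Within an episode, $s_t'=s_{t+1}$. The differences $(V_t-V_{t+1})(s_{t+1})$ with $t<n-1$ sum to at most $|\mathcal S|H\le XH$. The value $V_t(\bot)$ vanishes except at $t=0$, and the last term $V_{n-1}(s'_{n-1})$ is at most $H$. Therefore
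$$
\sum_{t<n}\{V_t(s_t)-V_t(s_t')\}\ge\sum_{t\in\mathcal I_n}V_t(s_t)-(X+2)H .
$$
Summing (S.9) and using (S.8) and (S.10) proves (ii). $\blacksquare$

## S3 Proofs of results in Section 3.2

The memory bounds follow from Section 4. The bounds $HK$ and $T$ hold because rewards lie in $[0,1]$.

### S3.1 Proof of Theorem 3

If $K<SAH$, then $HK\le\sqrt{SAH^3K}$ and there is nothing to prove. Otherwise take $\eta=\sqrt{K/(SAH)}\ge1$.

The optimal value function on the stage-augmented states is a $0$-subsolution. By Theorem 2(i), no alarm occurs and $V_t\ge V^*$. Since $N_T=KH+H(K+1)\le3KH$, part (ii) gives
$$
\sum_{k=1}^KV^*(s^k)-\sum_{t<T}R_t\le4C_0\ell^6\sqrt{SAH^3K}.
$$

An update changes $Q$ only at the current stage, which is not visited again in the same episode. Episode $k$ therefore follows $\pi_k$ exactly. Its total reward lies in $[0,H]$ and has conditional mean $V^{\pi_k}(s^k)$. By Azuma–Hoeffding,
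$$
\sum_{t<T}R_t-\sum_{k=1}^KV^{\pi_k}(s^k)\le H\sqrt{K\ell}
$$
with probability at least $1-e^{-2\ell}$. Adding the two displays proves the claim. $\blacksquare$

### S3.2 Proof of Theorem 4

If $\Delta\ge1$, then $T\le\ell^6\sqrt{XHT}$ and the claim is immediate. Assume $\Delta<1$.

Let $k_*$ be the first index with $g_k\le\rho^*$. Then $g_{k_*}\ge\rho^*-\Delta$ and $k_*\le T$. For $k\le k_*$, put
$$
\Delta_k=\max\{g_k-\rho^*,\Delta\}\le1,\qquad \eta_k=C_0\ell^6/\Delta_k\ge1 .
$$
These numbers are deterministic. Apply Theorem 2 to run $k$ with $\eta=\eta_k$, conditionally on the history at its start. At most $T$ runs begin, so all the conclusions hold with probability at least $1-\delta$.

The function $h^*-\min h^*$, extended by zero at $\bot$, is a $g_{k_*}$-subsolution. Hence run $k_*$, if it begins, raises no alarm. No run after $k_*$ is made.

Suppose that run $k$ makes $n_k$ steps. There are no terminations, so $N_{n_k}=n_k+H$. Theorem 2(ii) gives
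$$
\begin{aligned}
\sum_{t\in\text{run }k}(\rho^*-R_t)
&\le n_k(\rho^*-g_k)+\Delta_k(n_k+H)+C_0^2\ell^{12}XH/\Delta_k\\
&\le2\Delta n_k+2C_0^2\ell^{12}XH/\Delta_k .
\end{aligned}
$$
The second line uses $\rho^*-g_k+\Delta_k\le2\Delta$ and $\Delta_k\le1$.

For $2\le i\le k_*$ we have $\Delta_{k_*-i}\ge(i-1)\Delta$. Consequently
$$
\sum_{k\le k_*}\frac1{\Delta_k}\le\frac{3+\ln T}{\Delta}\le\frac\ell\Delta .
$$
Summing over the runs bounds the regret by
$$
2\Delta T+2C_0^2\ell^{13}XH/\Delta\le C\ell^7\sqrt{XHT}. \qquad\blacksquare
$$

### S3.3 Proof of Corollary 1

The regret is at most $T$, so we may assume $T\ge XH$. Take $\eta=\sqrt{T/(XH)}$.

Under the reported transitions, the expectation of a function vanishing at $\bot$ is $\gamma$ times its expectation under the real transitions. Thus $V_\gamma^*$ is a $0$-subsolution, and Theorem 2 gives
$$
\sum_{t\in\mathcal I_T}V_\gamma^*(s_t)-\sum_{t<T}R_t\le C_0\ell^6(N_T/\eta+\eta XH).
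$$

Lemma S.1(c), applied to the termination indicators with $\theta=1$, gives $K_T\le1+2T/H+\ell$. Hence $N_T\le3T+2\ell H$.

For $t\ge1$, reveal the real state $s_t$ before the coin that determines $s'_{t-1}$. The variables
$$
\{\mathbf 1(s'_{t-1}=\bot)-(1-\gamma)\}V_\gamma^*(s_t)
$$
are then martingale differences. They are at least $-H$ and have conditional variance at most $H$. Lemma S.1(a) with $\theta=\eta H$, together with $0\in\mathcal I_T$, gives
$$
(1-\gamma)\sum_{t<T}V_\gamma^*(s_t)\le\sum_{t\in\mathcal I_T}V_\gamma^*(s_t)+T/\eta+\ell\eta H .
$$
Combine these bounds and use $H\le\sqrt{XHT}$. The total failure probability is at most $\delta/(2T)+2e^{-\ell}\le\delta$. $\blacksquare$

## S4 Proofs of the auxiliary lemmas

### S4.1 Proof of Lemma S.1

We use the elementary inequalities
$$
e^y\le1+y+y^2\quad(y\le1),\qquad
e^{y-y^2}\le1+y\quad(y\ge-\tfrac12),\qquad
e^y\le1+2y\quad(0\le y\le1).
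$$
In cases (a), (b) and (c), respectively, they show that the factors
$$
\exp\Big(-\frac{Y_t}\theta-\frac{\mathbb E_tY_t^2}{\theta^2}\Big),\qquad
\exp\Big(\frac{Y_t}\theta-\frac{Y_t^2}{\theta^2}\Big),\qquad
\exp\Big(\frac{Y_t-2\mathbb E_tY_t}\theta\Big)
$$
have conditional mean at most one. Apply Ville's inequality to their running products. $\blacksquare$

### S4.2 Proof of Lemma S.2

Condition on $\mathcal F_b$. The function $D_b$ is then fixed, and the steps that supply samples are selected predictably. The $\xi_i$ are therefore martingale differences with conditional variance $\sigma^2$, and $\xi_i\ge-\mu$.

There are at most $\ell$ numbers $\vartheta=2^k\varepsilon$ with $k\ge0$ and $2\mu\le\vartheta\le HT$. Apply Lemma S.1(b) to each of them, and Lemma S.1(a) to $\theta$. With the stated probability, for every $m$ and every such $\vartheta$, the sum $w=\sum_{i\le m}\xi_i$ satisfies
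$$
w\le\vartheta^{-1}\sum_{i\le m}\xi_i^2+\ell\vartheta,
\qquad
-w\le m\sigma^2/\theta+\ell\theta. \tag{S.11}
$$
We also have the identity $\sum_{i\le m}\xi_i^2=U+w^2/m$.

Suppose that $L>\mu$. Then
$$
w>9(\sqrt{\ell U}+\ell\bar Z+\ell\varepsilon).
$$
Choose $\vartheta=2^k\varepsilon$ in the interval $(w/(4\ell),\,w/(2\ell)]$. This value is admissible, because $w/(4\ell)>2\mu+\varepsilon$ and $w\le HT$. Since $w/m\le\bar Z$, the first inequality in (S.11) gives
$$
w\le\frac{4\ell U}w+4\ell\bar Z+\frac w2\le\Big(\frac4{81}+\frac49+\frac12\Big)w<w .
$$
This contradiction shows that $L\le\mu$.

For the other bound, if $m\le9\ell$ then $\mu-L\le\mu\le9\ell\theta/m$. If $m>9\ell$, then (2) gives
$$
\mu-L\le\Big(1-\frac{9\ell}m\Big)(\mu-\bar Z)+\frac{9\ell(\mu+\varepsilon)+9\sqrt{\ell U}}m .
$$
Now use the second inequality in (S.11), together with $U\le\sum_{i\le m}\xi_i^2$ and $\mu+\varepsilon\le\theta$. $\blacksquare$

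### S4.3 Proof of Lemma S.3

The product
$$
\prod_{t<n}\frac{H+W_t(s_t')}{H+P_{x_t}W_t}
$$
is a positive martingale starting at one. By Ville's inequality, with probability at least $1-e^{-\ell}$, all $n\le n_*$ satisfy
$$
\sum_{t<n}\ln\frac{H+W_t(s_t')}{H+W_t(s_t)}\le\ell+\sum_{t<n}\ln\frac{H+P_{x_t}W_t}{H+W_t(s_t)} .
$$

Within an episode, $W_t(s_t')\ge W_{t+1}(s_{t+1})$. The terms on the left therefore sum to at least $-\ln2$ over each episode, and to at least $-K_n$ in total.

When $z_t\ge0$, the corresponding term on the right is at most
$$
\frac{1-z_t}{H+W_t(s_t)}\le\frac1H-\frac{z_t}{2H}.
$$
Rearranging gives $\sum_{t<n}z_t\le2(n+HK_n+\ell H)$. $\blacksquare$

## References

Azar, M. G., Osband, I. and Munos, R. (2017). Minimax regret bounds for reinforcement learning. *ICML*.

Bentley, J. L. and Saxe, J. B. (1980). Decomposable searching problems I: Static-to-dynamic transformation. *Journal of Algorithms* 1, 301–358.

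Boone, V. and Zhang, Z. (2024). Achieving tractable minimax optimal regret in average reward MDPs. *NeurIPS*.

Domingues, O. D., Ménard, P., Kaufmann, E. and Valko, M. (2021). Episodic reinforcement learning in finite MDPs: Minimax lower bounds revisited. *ALT*.

Fan, X., Grama, I. and Liu, Q. (2015). Exponential inequalities for martingales with applications. *Electronic Journal of Probability* 20.

Fruit, R., Pirotta, M., Lazaric, A. and Ortner, R. (2018). Efficient bias-span-constrained exploration-exploitation in reinforcement learning. *ICML*.

Hajiabolhassan, H. and Ortner, R. (2023). Online regret bounds for satisficing in MDPs. *European Workshop on Reinforcement Learning*.

Ham, D., Yu, M. and Jacobson, T. (2026). Preprint on renewable estimation and linear hypothesis testing in high-dimensional online $M$-estimation. arXiv, October 2026.

Jaksch, T., Ortner, R. and Auer, P. (2010). Near-optimal regret bounds for reinforcement learning. *Journal of Machine Learning Research* 11, 1563–1600.

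Ji, X. and Li, G. (2023). Regret-optimal model-free reinforcement learning for discounted MDPs with short burn-in time. *NeurIPS*.

Jin, C., Allen-Zhu, Z., Bubeck, S. and Jordan, M. I. (2018). Is Q-learning provably efficient? *NeurIPS*.

Jin, Y., Karmarkar, I., Sidford, A. and Wang, J. (2024). Truncated variance reduced value iteration. *NeurIPS*.

Li, G., Shi, L., Chen, Y., Gu, Y. and Chi, Y. (2021). Breaking the sample complexity barrier to regret-optimal model-free reinforcement learning. *NeurIPS*.

Liu, S. and Su, H. (2020). Regret bounds for discounted MDPs. arXiv:2002.05138.

Sidford, A., Wang, M., Wu, X. and Ye, Y. (2018). Variance reduced value iteration and faster algorithms for solving Markov decision processes. *SODA*.

Wei, C.-Y., Jafarnia-Jahromi, M., Luo, H., Sharma, H. and Jain, R. (2020). Model-free reinforcement learning in infinite-horizon average-reward Markov decision processes. *ICML*.

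Zamir, G., Zurek, M. and Chen, Y. (2026). Optimal variance-dependent regret bounds for infinite-horizon MDPs. arXiv preprint.

Zhang, Z., Chen, Y., Lee, J. D. and Du, S. S. (2024). Settling the sample complexity of online reinforcement learning. *COLT*.

Zhang, Z. and Ji, X. (2019). Regret minimization for reinforcement learning by evaluating the optimal bias function. *NeurIPS*.

Zhang, Z. and Xie, Q. (2023). Sharper model-free reinforcement learning for average-reward Markov decision processes. *COLT*.

Zhang, Z., Zhou, Y. and Ji, X. (2020). Almost optimal model-free reinforcement learning via reference-advantage decomposition. *NeurIPS*.
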